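\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newcounter{nomer}
\newtheorem{thm}{Theorem}[nomer]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\noindent Analyse fonctionnelle/\emph{Functional analysis}
\bigskip

\noindent{\Large\bf Concentration property of matrix groups\\[.1cm]
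in the rank metric and in the operator norm}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small{\bf Abstract} --- \sl We show that, for every field $F$, the rank
completion $A(F)$ of $\bigcup_n\GL_{2^n}(F)$ is extremely amenable. This
settles the open problem of the amenability of $A(\Q)$. The proof rests on a
finite-dimensional form of Fell's absorption principle, valid over any ring.
By the same method we determine which groups of unitary operators have Milman's
concentration property on the unitary group with the norm topology, and we
identify the universal minimal flow of the automorphism group of a Cuntz
algebra with its state space.}
\bigskip

\noindent{\large\bf Propriété de concentration des groupes de matrices pour la
distance du rang et pour la norme d'opérateur}
\medskip

{\small{\bf Résumé} --- \it Pour tout corps $F$, le complété $A(F)$ de
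$\bigcup_n\GL_{2^n}(F)$ pour la distance du rang est extrêmement moyennable.
La même méthode caractérise les groupes d'opérateurs unitaires ayant la
propriété de concentration sur le groupe unitaire normique, et fournit le flot
minimal universel du groupe des automorphismes d'une algèbre de Cuntz.}

\subsection*{Version française abrégée}
Le groupe $A(F)$ est celui des unités de l'anneau continu de von Neumann sur
$F$. Carderi et Thom \cite{CT} ont établi sa moyennabilité extrême lorsque $F$
est fini. Le cas $F=\Q$ restait ouvert \cite{ST}.
\smallskip

\noindent{\bf Théorème A.} --- {\it Le groupe $A(F)$ est extrêmement
moyennable, quel que soit le corps $F$, commutatif ou non.}
\smallskip

Voici le point essentiel. Étant donné des matrices inversibles
$u_1,\dots,u_r$, il existe des matrices de permutation $p_1,\dots,p_r$ telles
que les $u_e\otimes p_e$ soient simultanément conjuguées aux $1\otimes p_e$, à
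une erreur de rang relatif arbitrairement petit près. Pour la norme
d'opérateur, on obtient les résultats suivants.
\smallskip

\noindent{\bf Théorème B.} --- {\it Un sous-groupe $G$ de $U(\ell^2)$ fixe un
point dans tout flot compact du groupe normique $U(\ell^2)$ si et seulement
s'il préserve un état de l'algèbre de Calkin et si ses familles finies sont
matricielles au sens du \S3.}
\smallskip

\noindent{\bf Théorème C.} --- {\it Pour $2\le n\le\infty$, le flot minimal
universel de $\Aut(\mathcal O_n)$ est l'espace des états de $\mathcal O_n$.}

\medskip\noindent\rule{6cm}{.4pt}

\subsection*{\S\arabic{nomer}. Introduction}
Let a group $G$ act by isometries on a metric space $X$. In Milman's
terminology, $(X,G)$ has the \emph{concentration property} if, whenever $X$ is
covered by finitely many sets, one of them is such that any finitely many
translates of any of its $\e$-neighbourhoods meet. Pestov \cite{P1} proved that
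a discrete group is amenable exactly when it has this property on the unit
sphere of each of its infinite-dimensional unitary representations. He
completed the picture for spheres in \cite{P2}.

The property is strongest when $X$ is itself a group $\G\supseteq G$ with a
bi-invariant metric. It then says that $G$ fixes a point in every compact
$\G$-space. For $G=\G$ this is \emph{extreme amenability}. Two basic examples
of extremely amenable groups are the following.

(1) The group $U(\infty)=\bigcup_nU(n)$ with the operator norm (Gromov and
Milman \cite{GrM}).

(2) For a finite field $F$, the completion $A(F)$ of $\bigcup_n\GL_{2^n}(F)$ in
the normalized rank metric (Carderi and Thom \cite{CT}).

Both proofs use concentration of Haar measure on compact subgroups. Schneider
\cite{S1} extended the method to invariant means on amenable subgroups. Neither
version applies to the groups $\GL_n(\Q)$, which contain free subgroups. Indeed,
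the block-diagonal subgroup of $A(\Q)$ formed by the measurable maps
$[0,1]\to\GL_2(\Q)$ is not amenable \cite{PS}, and some continuous rings have
non-amenable unit groups \cite{S2}. This has left the following question, which
Schneider and Thom \cite{ST} recently stressed as open: \emph{is $A(\Q)$
amenable, or, equivalently, extremely amenable?}

Our main result is a positive answer for every field, and in fact for every ring
with a rank function (Th.~\ref{main}). We do not look for good subgroups
containing the given matrices. Instead we tensor the matrices with permutations
and show that they then become almost conjugate to permutations
(Prop.~\ref{fell}). A fixed point lemma (Lemma~\ref{defect}) shows that this is
enough.

The same lemma works for the operator norm. It describes the groups of unitaries
with the concentration property on $U(\HH)$, and so lifts the theorem of
\cite{P1} from the sphere to the whole unitary group (Th.~\ref{uh},
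Corol.~\ref{amen}). It extends (1) from $\C$ to all unital nuclear
$C^*$-algebras (Th.~\ref{stable}); compare the earlier results on
norm-amenability in \cite{AST,Oz}. Finally, it yields the universal minimal flow
of $\Aut(\mathcal O_n)$ (Th.~\ref{umf}). The closest result known to us is the
computation for the noncommutative Poulsen simplex in \cite{BLLM}.

\stepcounter{nomer}
\subsection*{\S\arabic{nomer}. A criterion for fixed points}
Let $\G$ be a group with a bounded bi-invariant pseudometric $d$. Let $\sigma\G$
be its Samuel compactification, the spectrum of the algebra $C^b_u(\G)$ of
bounded uniformly continuous functions. This is the greatest ambit of $\G$. For
a subgroup $G$, the following are therefore equivalent \cite{P1}: the pair
$(\G,G)$ has the concentration property; $G$ fixes a point of $\sigma\G$; $G$
fixes a point in every non-empty compact $\G$-space.

As in \cite{BMT}, for $x,y\in\sigma\G$ put $d(x,y)=\sup|f(x)-f(y)|$, the
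supremum being over real $1$-Lipschitz functions $f$ on $\G$. This is a lower
semicontinuous $\G$-invariant metric, and $d(gx,hx)\le d(g,h)$.

A \emph{tuple} is a finite family $u=(u_1,\dots,u_r)$. Operations on tuples are
entrywise, and the distance between tuples is the largest distance between
corresponding entries. For a tuple in $\G$ put
\[
\delta(u)=\inf_{x\in\sigma\G}\ \max_e\ d(u_ex,x).
\]

\begin{lemma}\label{defect}
\textup{(a)} The pair $(\G,G)$ has the concentration property if and only if
$\delta(u)=0$ for all tuples $u$ in $G$.

\textup{(b)} One has $\delta(wuw^{-1})=\delta(u)$ for $w\in\G$, and
$|\delta(u)-\delta(v)|\le d(u,v)$.

\textup{(c)} Let $s$ be a tuple in an extremely amenable subgroup $K$ of $\G$.
Then $\delta(s)=0$. If $K$ commutes with the entries of $u$, then
$\delta(u)\le\delta(us)$.
\end{lemma}

\begin{proof}
The sets $\{x\colon d(gx,x)\le\e\}$ are closed, so (a) follows by compactness.
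Part (b) and the first assertion of (c) are immediate.

Inversion is an isometry of $K$. Hence $C^b_u(K)$ has a multiplicative mean $m$
invariant under \emph{right} translations. Given $x\in\sigma\G$, the formula
$f(y)=m_k[f(kx)]$, $f\in C(\sigma\G)$, defines a character, that is, a point
$y\in\sigma\G$. We have
\[
f(u_ey)=m_k[f(u_ekx)]=m_k[f(ku_ex)]=m_k[f(ku_es_ex)].
\]
For $1$-Lipschitz $f$ this differs from $f(y)$ by at most $d(u_es_ex,x)$. Thus
$d(u_ey,y)\le d(u_es_ex,x)$ for all $e$.
\end{proof}

As $K$ we use continuous homomorphic images of two extremely amenable groups.
One is $U(\infty)$. The other is $\Sym(2^\infty)=\bigcup_n\Sym(2^n)$, with the
embeddings $p\mapsto p\otimes1_2$ and the normalized Hamming metric. It is
extremely amenable by Maurey's inequality \cite{Ma} and the theorem of
\cite{GrM} on L\'evy groups; see \cite{GP}. This is the only place where
concentration of measure enters.

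\stepcounter{nomer}
\subsection*{\S\arabic{nomer}. Rank metric, absorption, and the group $A(\Q)$}
By Fell's principle, tensoring any representation of a group with the regular
one gives a multiple of the regular one. Here is a finite-dimensional
substitute for free groups.

\begin{prop}\label{fell}
For all integers $r,M\ge1$ there are a finite set $X$ and $X\times X$
permutation matrices $p_1,\dots,p_r$ with the following property. For any
invertible elements $u_1,\dots,u_r$ of any unital ring $R$, there is an
invertible $X\times X$ matrix $Y$ over $R$ such that each matrix
\[
u_ep_eY-Yp_e
\]
vanishes outside the union of at most $2|X|/M$ rows and at most $2|X|/M$
columns.
\end{prop}

\begin{proof}
Let $\Gamma$ be the free group on $a_1,\dots,a_r$, with word length $|\gamma|$.
Put $L=M^2$ and let $B\subset\Gamma$ be the ball $|\gamma|\le L$. Since $\Gamma$
is residually finite, it has a finite quotient $Q$ into which $B$ injects.

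\emph{The permutations.} Let $X$ consist of the pairs $x=(z,h)$, where
\[
z\colon Q\times\{1,\dots,r\}\to\{-M,\dots,M\},\qquad h\in\{0,\dots,L-1\}.
\]
We regard $z(q,e)$ as a label on the Cayley edge from $q$ to $qa_e$, and call
$\ell(x)=h$ the \emph{height} of $x$. The formulae
\[
(z,h)a_e=\bigl(z',\ h+z(1,e)\bmod L\bigr),\qquad z'(q,i)=z(a_eq,i),
\]
define permutations of $X$, hence a right action of $\Gamma$. Let $p_e$ have
entry $1$ at each place $(x,xa_e)$.

Denote by $(x,e)$ the edge from $x$ to $xa_e$, and give it the label $z(1,e)$.
The edge $(x\gamma,e)$ then has label $z(\gamma,e)$, with $\gamma$ read in $Q$.
Call $(x,e)$ \emph{good} if
\[
|z(1,e)|<M\quad\text{and}\quad 0\le h+z(1,e)\le L-1,
\]
and \emph{bad} otherwise. Along a good edge the height changes by exactly the
label. For fixed $e$, the proportion of bad edges is at most
$2/(2M+1)+M/L\le2/M$.

\emph{Twins.} The \emph{twin} of $x=(z,h)$ is $x^+=(z^+,h)$, where
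\[
z^+(\gamma,e)\equiv z(\gamma,e)+|\gamma a_e|-|\gamma|\pmod{2M+1}
\quad\text{if }\gamma,\gamma a_e\in B,
\]
and all other labels are unchanged. This is well defined because $B$ injects
into $Q$. The map $x\mapsto x^+$ is a permutation of $X$ preserving height.

The reduced word of $\gamma\in\Gamma$ spells one path starting at $x$ and one
starting at $x^+$. Let $T(x)$ be the set of $\gamma$ for which both paths use
only good edges, traversed in either direction. We claim that
\begin{equation}\label{height}
\ell(x^+\gamma)-\ell(x\gamma)=|\gamma|\qquad(\gamma\in T(x)).
\end{equation}
Suppose first that $|\gamma|\le L$. The labels on the first path lie strictly
between $-M$ and $M$, so no reduction modulo $2M+1$ occurs in the corresponding
labels of the second. Whether a letter is $a_e$ or $a_e^{-1}$, the second path
therefore gains exactly one more unit of height on it than the first. This
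gives \eqref{height} for $|\gamma|\le L$.

Heights differ by less than $L$, so $T(x)$ contains no word of length $L$. As
$T(x)$ is closed under taking prefixes, it lies in $B$. Thus $T(x)$ is finite
and \eqref{height} holds throughout.

\emph{The matrix.} Let $u\colon\Gamma\to R^\times$ be the homomorphism with
$u(a_e)=u_e$. Writing $E(y,y')$ for the matrix units, put
\[
Y=\sum_{x\in X}\ \sum_{\gamma\in T(x)}u(\gamma)^{-1}E(x\gamma,x^+\gamma).
\]
The terms with $\gamma=1$ add up to a permutation matrix $\Pi$ preserving
height. By \eqref{height}, every other term sits at a place $(y,y')$ with
$\ell(y')>\ell(y)$. Hence $\Pi^{-1}Y-1$ is nilpotent and $Y$ is invertible.

Suppose that the edges $(y,e)$ and $(y',e)$ are both good. If $x\gamma=y$ and
$x^+\gamma=y'$, then $\gamma\in T(x)$ if and only if $\gamma a_e\in T(x)$,
because the paths of these two words differ only by those two edges. Thus
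$(x,\gamma)\mapsto(x,\gamma a_e)$ is a bijection between the terms contributing
to $Y(y,y')$ and those contributing to $Y(ya_e,y'a_e)$. Since
$u_eu(\gamma a_e)^{-1}=u(\gamma)^{-1}$, we get
\[
u_eY(ya_e,y'a_e)=Y(y,y').
\]
The two sides are the entries of $u_ep_eY$ and $Yp_e$ at the place $(y,y'a_e)$.
So these matrices can differ only in the rows $y$ with $(y,e)$ bad and the
columns $y'a_e$ with $(y',e)$ bad.
\end{proof}

\begin{remark}
The distance to the root of a tree is far from being an invariant function. The
proof hides it in the large random increments of the height. Conjugation by a
triangular operator built from the geodesics to a root, with an error of small
rank, recalls the construction of Pytlik and Szwarc \cite{PSz}.
\end{remark}

A \emph{rank function} on a unital ring $R$ assigns a number $\rk a\ge0$ to each
rectangular matrix $a$ over $R$, so that
\[
\rk1=1,\qquad \rk(ab)\le\min(\rk a,\rk b),\qquad \rk(a\oplus b)=\rk a+\rk b.
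\]
It follows that $\rk(a+b)\le\rk a+\rk b$, and that a matrix supported on $j$
rows, or on $j$ columns, has rank at most $j$. Let
$\G_R=\bigcup_n\GL_{2^n}(R)$, with the embeddings $a\mapsto a\otimes1_2$ and the
bi-invariant pseudometric $d(a,b)=2^{-n}\rk(a-b)$.

For a division ring $F$, the rank completion of $\bigcup_nM_{2^n}(F)$ is von
Neumann's continuous ring, and $A(F)$ is its group of units. A matrix of corank
$j$ becomes invertible after a change of rank $j$, so $\G_F$ is dense in $A(F)$.

\begin{thm}\label{main}
For every unital ring $R$ with a rank function, the group $\G_R$ is extremely
amenable. In particular, $A(F)$ is extremely amenable for every field, and for
every division ring, $F$.
\end{thm}

\begin{proof}
Let $u$ be a tuple in $\GL_k(R)$, where $k$ is a power of $2$. The subgroup
$K=1_k\otimes\Sym(2^\infty)$ commutes with $u$. It is extremely amenable,
because the rank distance of two permutations is at most their Hamming distance.

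Fix $M$ and apply Prop.~\ref{fell} to the ring $M_k(R)$. This gives
\[
\rk\bigl(u_e\otimes p_e-Y(1_k\otimes p_e)Y^{-1}\bigr)\le4k|X|/M.
\]
Write $2^n=q|X|+c$ with $0\le c<|X|$. Put $s_e=p_e^{\oplus q}\oplus1_c$, an
element of $\Sym(2^n)$, and $W=Y^{\oplus q}\oplus1_{kc}$. Then
\[
d\bigl(u\otimes s,\ W(1_k\otimes s)W^{-1}\bigr)\le4/M+2^{-n}|X|.
\]
By Lemma~\ref{defect}(b),(c),
\[
\delta(u)\le\delta(u\otimes s)\le\delta(1_k\otimes s)+4/M+2^{-n}|X|
=4/M+2^{-n}|X|.
\]
Letting $n\to\infty$ and then $M\to\infty$ gives $\delta(u)=0$, and
Lemma~\ref{defect}(a) applies. Finally, extreme amenability passes from a dense
subgroup to the whole group.
\end{proof}

\begin{remark}
The proof needs large matrix algebras commuting with the given elements. We do
not know whether the unit group of the ring affiliated with the hyperfinite
$\mathrm{II}_1$ factor is amenable in the rank topology.
\end{remark}

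\stepcounter{nomer}
\subsection*{\S\arabic{nomer}. Operator norm, nuclearity, and Milman's property}
In this section unitary groups carry the norm metric, and Hilbert spaces are
separable. Let $u,v$ be tuples of unitaries on Hilbert spaces, or on modules
$A^n$ over a unital $C^*$-algebra $A$. Write $u\prec_\e v$ if there is an
isometry $V$ with $\norm{Vu-vV}\le\e$. For tuples of contractions, write
$v\sim_\e w$ if a unitary conjugate of $v$ is within $\e$ of $w$. If $v'$ is the
compression of $v$ to the complement of the range of $V$, then
\begin{equation}\label{split}
u\prec_\e v\quad\Longrightarrow\quad v\sim_{2\e}u\oplus v'.
\end{equation}
Indeed, with $P=VV^*$, the difference between $v$ and $VuV^*+(1-P)v(1-P)$ is
$(vV-Vu)V^*+Pv(1-P)$, and $\norm{Pv(1-P)}\le\norm{v^*V-Vu^*}\le\e$.

A tuple $u$ in $U(A)$ is \emph{matricial} if for every $\e>0$ there is a tuple
$s$ in some $U(m)$, acting on $A^m$ by scalar matrices, with $u\prec_\e s$. For
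operators on a Hilbert space, this means $u\prec_\e s\otimes1_{\ell^2}$. The
latter property clearly passes to norm limits of conjugates, to direct summands,
and to tensor products with tuples of finite unitary matrices.

\begin{lemma}\label{matr}
Suppose that for every $\eta>0$ there are an isometry $V\colon A\to A^m$ and
contractions $t_e\in M_m(\C)$ with $\norm{V^*t_eV-u_e}\le\eta$. Then $u$ is
matricial. This is the case if $A$ is nuclear, or if $A=B(\HH)$ and $C^*(u)$ is
exact.
\end{lemma}

\begin{proof}
Dilate $t_e$ to a unitary $s_e\in U(2m)$ and replace $V$ by $V\oplus0$. Then
$|Vu_e-s_eV|^2=2-2\operatorname{Re}(u_e^*V^*s_eV)\le2\eta$.

In both cases mentioned, the inclusion $C^*(u)\to A$ is a nuclear map \cite{BO}.
So $u_e$ is close to $\varphi(\psi(u_e))$ for unital completely positive maps
$\psi\colon C^*(u)\to M_n(\C)$ and $\varphi\colon M_n(\C)\to A$. The square root
of the Choi matrix of $\varphi$ gives an isometry $V$ with
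$\varphi(t)=V^*(t\otimes1_n)V$.
\end{proof}

\begin{thm}\label{uh}
Let $\dim\HH=\infty$ and let $G$ be a subgroup of $U(\HH)$. The pair
$(U(\HH),G)$ has the concentration property if and only if
\begin{enumerate}
\item[(i)] $B(\HH)$ has a $G$-invariant state vanishing on compact operators,
and
\item[(ii)] every tuple in $G$ is matricial.
\end{enumerate}
\end{thm}

The proof applies Lemma~\ref{defect}(c) twice. The first application creates an
almost trivial summand. The second fills it with a scalar tuple that absorbs
everything else. The details are in the Appendix.

\begin{corol}\label{amen}
A countable group is amenable if and only if, in each of its unitary
representations on $\HH=\ell^2$, it fixes a point in every compact
$U(\HH)$-space.
\end{corol}

\begin{proof}
An amenable group fixes a state of the Calkin algebra. It also generates a
nuclear $C^*$-algebra, so Lemma~\ref{matr} gives (ii). Conversely, condition (i)
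for the regular representation of an infinite group gives an invariant mean.
\end{proof}

\begin{example}\label{kazh}
Let $\pi_n$ be irreducible finite-dimensional unitary representations of
$\mathrm{SL}_3(\Z)$ of unbounded dimension, and let $G$ be the image of
$\bigl(\bigoplus_n\pi_n\bigr)\oplus1_{\ell^2}$. Then (i) holds but (ii) fails.
Nevertheless $G$ fixes a point in every subflow of the Samuel compactification
$\sigma\s_\HH$ of the sphere. So the minimal $U(\HH)$-flows found in
$\sigma\s_\HH$ in \cite{P1} are not universal. See the Appendix.
\end{example}

For a unital $C^*$-algebra $A$, let $U_0(A\otimes\K)$ be the identity component
of the group of unitaries in $1+A\otimes\K$, where $\K$ denotes the compact
operators. It is the closure of $\bigcup_nU_0(M_n(A))$.

\begin{thm}\label{stable}
The group $U_0(A\otimes\K)$ is extremely amenable if and only if $A$ is nuclear.
\end{thm}

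\begin{proof}
Necessity is known: averaging over the group gives a conditional expectation
onto the commutant in every representation, and this forces nuclearity by the
theorems of Connes and Choi--Effros (cf.\ \cite{Oz}).

For sufficiency we use the rearrangement familiar from stable uniqueness
theorems \cite{Da,DE}. Let $u$ be a tuple in $U_0(M_n(A))$ and let $\e>0$.
Choose tuples $u=u^0,u^1,\dots,u^N=1_n$ in this group, consecutive ones being
within $\e$. By Lemma~\ref{matr} applied to $M_n(A)$, there are scalar tuples
$s^j$ with $u^j\prec_\e s^j$. Put $s=s^1\oplus\dots\oplus s^N$. By \eqref{split},
$u\oplus s$ and $1_n\oplus s$ are within $2\e$ of, respectively,
\[
u^0\oplus\bigoplus_{j=1}^N(u^j\oplus v^j)\qquad\text{and}\qquad
u^N\oplus\bigoplus_{j=1}^N(u^j\oplus v^j),
\]
for the same decomposition of the module and the same compressions $v^j$.

Let $W$ permute the $N+1$ displayed copies of $A^n$ cyclically, sending copy
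$j-1$ to copy $j$, and let it be the identity on their complement. It conjugates
the first tuple to within $\e$ of the second. Having finite order, $W$ lies in
the identity component. Lemma~\ref{defect} with $K=1_n\oplus U(\infty)$ now
gives
\[
\delta(u)\le\delta(u\oplus s)\le\delta(1_n\oplus s)+5\e=5\e.
\]
Thus $\delta$ vanishes on a dense set of tuples, hence on all tuples.
\end{proof}

\stepcounter{nomer}
\subsection*{\S\arabic{nomer}. Dynamical consequences}
Theorem~\ref{main} is a Ramsey theorem for matrices over an arbitrary field.

\begin{corol}
Let $F$ be a field, $E\subset\GL_k(F)$ a finite set, $c$ a positive integer and
$\e>0$. There is an $n$ such that, for every colouring of $\GL_{kn}(F)$ with $c$
colours, some $w\in\GL_{kn}(F)$ has the following property. All the matrices
$(g\otimes1_n)w$, $g\in E$, can be moved into one colour class by changes of rank
at most $\e kn$.
\end{corol}

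\begin{proof}
Otherwise take a bad colouring for each $n=2^j$. Their limit along a free
ultrafilter is a colouring of $\G_R$, where $R=M_k(F)$ has the normalized rank.
By Th.~\ref{main} it admits a suitable $w$. This fact involves only finitely many
matrices, so it holds for one of the bad colourings, a contradiction.
\end{proof}

\begin{corol}
Every countable group $\Lambda$ is a discrete subgroup of an extremely amenable
Polish group with a bi-invariant metric.
\end{corol}

\begin{proof}
Take the separated completion of $\G_R$, where $R=\Q[\Lambda]$ has the von
Neumann rank. Here $\rk(1-g)\ge1/2$ for all $g\ne1$ in $\Lambda$.
\end{proof}

In contrast with Example~\ref{kazh}, the sphere is a universal test space for
\emph{Kirchberg algebras}, that is, separable, simple, nuclear, purely infinite
$C^*$-algebras.

\begin{thm}\label{umf}
Let $A$ be a unital Kirchberg algebra acting irreducibly on $\HH$.

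\textup{(a)} Every minimal subflow of $\sigma\s_\HH$ is the universal minimal
flow of $U_0(A)$ with the norm topology.

\textup{(b)} The state space of $A$ is the universal minimal flow of the
point-norm closure of $\Ad U_0(A)$ in $\Aut(A)$.
\end{thm}

The point is that the stabilizer of a unit vector is one of the groups of
Th.~\ref{stable}. The proof is in the Appendix.

\begin{corol}
For $2\le n\le\infty$, the universal minimal flow of $\Aut(\mathcal O_n)$ is the
state space of the Cuntz algebra $\mathcal O_n$. In particular, it is
metrizable.
\end{corol}

\begin{proof}
The group $U(\mathcal O_n)$ is connected \cite{Cu}, and every automorphism of
$\mathcal O_n$ is approximately inner \cite{Ro}.
\end{proof}

\medskip\noindent\rule{6cm}{.4pt}

\stepcounter{nomer}
\subsection*{\S\arabic{nomer}. APPENDIX: the remaining proofs}\mbox{}
\medskip

\noindent{\bf Proof of Theorem \ref{uh}, necessity.}
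The state space of the Calkin algebra is a compact $U(\HH)$-space, which gives
(i).

For (ii), let $u$ be a tuple in $G$. A fixed point in $\sigma U(\HH)$ gives a
net of finitely supported probability measures $\mu$ on $U(\HH)$ such that each
$u_e\mu-\mu$ tends to zero on every Lipschitz function. This is weak convergence
for the Kantorovich norm. Passing to convex combinations, we make all these
norms smaller than a given $\eta>0$.

So there are a finitely supported $\mu$ and probability weights $c_e(w,w')$,
with both marginals equal to $\mu$, such that
\[
\sum_{w,w'}c_e(w,w')\norm{w-u_ew'}\le\eta.
\]
By Schur's test, the matrices $t_e(w,w')=c_e(w,w')(\mu(w)\mu(w'))^{-1/2}$,
indexed by the support of $\mu$, are contractions. The column
$V=(\mu(w)^{1/2}w^*)_w$ is an isometry. Moreover,
$V^*t_eV=\sum c_e(w,w')ww'^*$ is within $\eta$ of $u_e$. Lemma~\ref{matr}
applies. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{uh}, sufficiency.}
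By Lemma~\ref{defect}(b), $\delta$ makes sense for tuples on any
infinite-dimensional Hilbert space. Below, $\mathbf1$ is the trivial tuple on
such a space, and $v^\infty$ is the sum of countably many copies of $v$.
\smallskip

\emph{Step 1: if $v$ is matricial, then $\delta(v\oplus\mathbf1)=0$.}
Let $v\prec_\e S=s\otimes1_{\ell^2}$. Since $S\cong S^\infty$, \eqref{split}
gives $S\sim_{2\e}(v\oplus v')^\infty$. The last tuple absorbs $v$, so
$v\oplus S\sim_{4\e}S$. Realize $\mathbf1$ on $\ell^2\otimes\ell^2$ and apply
Lemma~\ref{defect} with $K=1\oplus(U(\infty)\otimes1)$:
\[
\delta(v\oplus\mathbf1)\le\delta(v\oplus S\oplus\mathbf1)
\le\delta(S\oplus\mathbf1)+4\e=4\e.
\]

Now fix a tuple $u=(u_1,\dots,u_r)$ in $G$, and let $D$ be the $C^*$-algebra
generated by $u$ and $\K$. Let $\rho$ be the image of $u$ in a faithful unital
representation of $D/\K$ of infinite multiplicity.
\smallskip

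\emph{Step 2: for every $\e>0$ there is a tuple $t$ of finite unitary matrices
with $\mathbf1\prec_\e\rho\otimes t$.}
By (ii), choose a tuple $s$ in $U(m)$ and an isometry
$V\colon\HH\to\C^m\otimes\ell^2$ with $\norm{Vu-(s\otimes1)V}\le\eta$.

Let $P$ be a projection of finite rank. The state in (i) is a weak${}^*$ limit
of normal states supported under $1-P$. Day's convexity argument yields a
density operator $b$ supported under $1-P$ with
$\norm{u_ebu_e^*-b}_1\le\eta^2$ for all $e$. By the Powers--St{\o}rmer
inequality, $\norm{u_eb^{1/2}-b^{1/2}u_e}_2\le\eta$. Therefore
\[
\norm{(s_e\otimes1)Vb^{1/2}-Vb^{1/2}u_e}_2\le2\eta,\qquad
\norm{Vb^{1/2}}_2=1.
\]
Split $Vb^{1/2}$ along the standard basis of $\ell^2$ into operators
$\HH\to\C^m$. One of them, once normalized, is an operator $T$ with
\[
\norm T_2=1,\qquad TP=0,\qquad \sum_e\norm{s_eT-Tu_e}_2^2\le4r\eta^2.
\]
Regard $T^*$ as a unit vector $\zeta\in\HH\otimes\C^m$. It is orthogonal to
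$P\HH\otimes\C^m$ and satisfies $\langle\Delta\zeta,\zeta\rangle\le4r\eta^2$,
where $\Delta=\sum_e|u_e\otimes\bar s_e-1|^2$.

Since $P$ was arbitrary, the essential spectrum of $\Delta$ meets $[0,4r\eta^2]$.
This essential spectrum is the spectrum of $\sum_e|\rho_e\otimes\bar s_e-1|^2$.
As $\rho$ has infinite multiplicity, the spectral subspace of the latter
operator for $[0,5r\eta^2]$ is infinite-dimensional. Thus
$\mathbf1\prec_\e\rho\otimes\bar s$ once $5r\eta^2\le\e^2$.
\smallskip

\emph{Step 3: $\delta(u)=0$.}
By Voiculescu's theorem \cite[\S1.7]{BO}, $u\sim_\e u\oplus\rho$ for every
$\e>0$. So $\delta(u)=\delta(u\oplus\rho)$, and $u\oplus\rho$ is matricial. Take
$t$ from Step 2. Write $\rho\cong\rho\otimes1_{\ell^2}$ and use
Lemma~\ref{defect}(c) with $K=1\oplus(1\otimes U(\infty))$. This gives
\[
\delta(u\oplus\rho)\le\delta(v),\qquad
\text{where }v=u\oplus(\rho\otimes t)\oplus\rho.
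\]
The tuple $v$ is matricial, being a summand of $(u\oplus\rho)\otimes(1\oplus t)$.
Also $\mathbf1\prec_\e v$. Hence
$v\sim_{2\e}\mathbf1\oplus v'\cong\mathbf1\oplus\mathbf1\oplus v'$, and so
$v\sim_{4\e}v\oplus\mathbf1$. By Step 1, $\delta(v)\le4\e$. \qed
\medskip

\noindent{\bf Details of Example \ref{kazh}.}
The trivial summand gives (i). Suppose that (ii) holds, and let $u$ come from
$r$ generators of $\mathrm{SL}_3(\Z)$. For each $\e$ there is then one tuple $s$
in some $U(m)$ with $\pi_n\prec_\e s\otimes1$ for all $n$.

Split the isometry as in Step 2. We get an operator $T$ of rank at most $m$ on
the space of $\pi_n$, with $\norm T_2=1$ and
$\norm{s_eT-T\pi_n(e)}_2\le\sqrt r\,\e$. By the Powers--St{\o}rmer inequality,
$|T|$ is $O(\sqrt\e)$-invariant under conjugation by the generators. Property
(T) and irreducibility put $|T|$ within $O(\sqrt\e)$ of the scalars, uniformly
in $n$ and $m$. But its distance from the scalars is at least
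$(1-m/\dim\pi_n)^{1/2}$. For small $\e$ and large $\dim\pi_n$ this is a
contradiction.

Let $P$ be the projection onto the space of $\bigoplus_n\pi_n$. It has infinitely
many mutually orthogonal conjugates. Hence every subflow of $\sigma\s_\HH$
contains a point where the extension of $\xi\mapsto\norm{P\xi}^2$ vanishes. Such
a point is $G$-fixed, since $\norm{g\xi-\xi}\le2\norm{P\xi}$. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{umf}.}
We use Kadison's transitivity theorem \cite[2.7.5]{Ped}: on a finite-dimensional
subspace, any self-adjoint $y\in B(\HH)$ agrees with a self-adjoint $h\in A$ of
norm at most $2\norm y$. Exponentiating, we obtain for unit vectors $\eta,\eta'$
\begin{equation}\label{kad}
\text{an element }w\in U_0(A)\text{ with }w\eta=\eta'\text{ and }
\norm{w-1}\le C\norm{\eta-\eta'},
\end{equation}
where $C$ is an absolute constant. Note also that $A\cap\K(\HH)=0$.

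(a) Fix $\xi\in\s_\HH$ and consider the hereditary subalgebra
$B=\{a\in A\colon a\xi=a^*\xi=0\}$. By transitivity it acts non-degenerately on
$\xi^\perp$. It has no unit, since otherwise $A$ would contain a projection of
rank one. A separable, non-unital, simple, purely infinite algebra is stable, by
Zhang's dichotomy \cite{Ro}. So $B\cong pBp\otimes\K$ for a non-zero projection
$p\in B$, and $pBp$ is unital and nuclear.

The inclusion $B\subset A$ induces an isomorphism on $K_1$, and $K_1(B)$ is the
group of components of the unitaries in $1+B$. It follows that the stabilizer of
$\xi$ in $U_0(A)$ is $U_0(pBp\otimes\K)$. By Th.~\ref{stable}, this stabilizer
fixes a point $x$ in any given compact $U_0(A)$-space $Z$.

By \eqref{kad}, the formula $\theta(w\xi)=wx$ defines a uniformly continuous
equivariant map $\theta\colon\s_\HH\to Z$. It extends to $\sigma\s_\HH$. Hence a
minimal subflow of $\sigma\s_\HH$ maps onto every minimal flow, which proves (a).
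\smallskip

(b) Write $\omega_\eta$ for the vector state of $\eta$. We need a uniform
version of a lemma of Kishimoto, Ozawa and Sakai \cite{KOS}, and we follow their
argument.

\begin{lemma}\label{homog}
Let $u$ be a tuple in $U(A)$ and let $\e>0$. There is a weak${}^*$ entourage of
the state space with the following property. Whenever it contains
$(\omega_\eta,\omega_{\eta'})$, there is $w\in U_0(A)$ with $w\eta=\eta'$ and
$\norm{wu-uw}\le C'\e$. Here $C'$ is an absolute constant.
\end{lemma}

\begin{proof}
By Lemma~\ref{matr}, choose an isometry $V=(v_1,\dots,v_m)^{\mathrm t}$ over $A$
and a scalar tuple $s$ with $\norm{Vu-sV}\le\e$. For $h\in A$ put
$\Phi(h)=\sum_iv_i^*hv_i$. Since $1_m\otimes h$ commutes with $s$, we have
$\norm{\Phi(h)u-u\Phi(h)}\le2\e\norm h$.

Let $R_\eta\colon\C^m\to\HH$ send the $i$-th basis vector to $v_i\eta$. The
matrix $R_\eta^*R_\eta$ has entries $\omega_\eta(v_i^*v_j)$. As our entourage we
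take the condition $\norm{R_\eta^*R_\eta-R_{\eta'}^*R_{\eta'}}_1<\e^2$.

Suppose first that $R_\eta$ and $R_{\eta'}$ have orthogonal ranges. Write
$R_\eta=J|R_\eta|$ and $R_{\eta'}=J'|R_{\eta'}|$, where $J,J'$ are isometries
with orthogonal ranges. Choose a self-adjoint $h\in A$ with $\norm h\le2$ that
agrees with $J'J^*+JJ'^*$ on these ranges. By the Powers--St{\o}rmer inequality,
$\norm{hR_\eta-R_{\eta'}}_2\le\e$ and $\norm{hR_{\eta'}-R_\eta}_2\le\e$.

Thus $k=\Phi(h)$ satisfies $\norm{k\eta-\eta'}\le\e$ and
$\norm{k\eta'-\eta}\le\e$, whence $\norm{(k\mp1)(\eta\pm\eta')}\le2\e$. The
unitary $w_0=\exp(i\pi(1-k)/2)$ therefore has
\[
\norm{w_0\eta-\eta'}\le\pi\e,\qquad \norm{w_0u-uw_0}\le2\pi\e.
\]
Correct $w_0$ by \eqref{kad} to obtain $w$.

In general, Glimm's lemma \cite[1.4.11]{BO} provides a unit vector $\eta''$
orthogonal to all $v_i^*v_j\eta$ and $v_i^*v_j\eta'$, with $\omega_{\eta''}$ as
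close to $\omega_\eta$ as we wish. Apply the first case to $(\eta,\eta'')$ and to
$(\eta'',\eta')$.
\end{proof}

Let $Z$ be a compact space with a continuous action of
$\overline{\Ad U_0(A)}$, and let $\theta$ be as in (a). Since
$\theta(w\eta)=\Ad w\cdot\theta(\eta)$, Lemma~\ref{homog} shows that
$\theta(\eta)$ is a weak${}^*$ uniformly continuous function of $\omega_\eta$.
Vector states are dense, by Glimm's lemma. So we get a continuous map from the
state space to $Z$. It is equivariant for $\Ad U_0(A)$, hence for its closure.

It remains to check that the state space is minimal. Let $\varphi$ be a state
and $a\in A$ a non-scalar self-adjoint element. Take $\lambda$ strictly between
the least and the greatest points of the spectrum of $a$. The hereditary
subalgebra generated by $(a-\lambda)_+$ contains a projection $p\ne0,1$, and
$pap\ge\lambda p$. As $A$ has infinitely many orthogonal non-zero projections,
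there is a projection $q\ne0,1$ with $\varphi(q)$ arbitrarily small.

By Cuntz \cite{Cu}, in a simple purely infinite algebra every projection is
equivalent to a subprojection of any non-zero one, and non-zero projections with
the same $K_0$-class are equivalent. Hence $w(1-q)w^*\le p$ for some unitary $w$.
Also $U/U_0=K_1$ for both $A$ and $qAq$ \cite{Cu}. After multiplying $w$ on the
right by a unitary of $qAq+(1-q)$, we may therefore assume that $w\in U_0(A)$.

The state $\varphi(w^*\cdot w)$ takes a value arbitrarily close to $1$ at $p$.
So the supremum of $a$ on the orbit of $\varphi$ is the top of its spectrum. By
the Hahn--Banach theorem, the closed convex hull of the orbit is the whole state
space. By the converse of the Krein--Milman theorem, the closure of the orbit
contains all pure states. These include the states $\omega_\eta$, so the orbit is
dense. \qed

\end{document}
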